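\documentclass[12pt]{amsart}

\usepackage{amssymb}
\usepackage{latexsym}
\usepackage{amsmath}

\def\z{{\mathbb Z}}
\def\n{{\mathbb N}}
\def\f{{\mathbb F}}
\def\Count{\mathrm{Count}}
\def\Exist{\mathrm{Exist}}
\def\W{{\mathsf W}}
\def\So{{\mathsf S}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{coro}{Corollary}[section]
\newtheorem{exam}{Example}[section]
\newtheorem{rema}{Remark}[section]

\newtheorem{pro}{Problem}
\newtheorem{thm}{Theorem}

\begin{document}

\title{Complexity of planar homomorphism problems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract.} A finite graph $X$ generates a planar algebra, whose closed diagrams count homomorphisms from planar graphs to $X$. One would like to classify graphs by the difficulty of computing these numbers, or of deciding whether they vanish. Without planarity both questions are answered by effective dichotomy theorems. We show that neither theorem has a planar analogue. Using the duality between planar algebras and quantum permutation groups, we prove that tractability of planar counting is undecidable, unless $\mathrm{FP}=\#\mathrm P$. We then prove that every problem in NP is polynomially equivalent to planar $X$-coloring, for some undirected graph $X$.

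\section*{Introduction}

A theorem of Hell and Ne\v set\v ril \cite{hn} says that deciding whether a graph has a homomorphism to a fixed simple graph $X$ is easy when $X$ is bipartite, and NP-complete otherwise. Bulatov \cite{bu2} and Zhuk \cite{zh} extended this dichotomy to all finite relational structures.

The situation for counting is similar. Computing the number of homomorphisms to $X$ is either in FP or $\#$P-complete, by Bulatov \cite{bu1}, and an algorithm of Dyer and Richerby \cite{dr} tells which case occurs. For complex weights see \cite{cc}, \cite{lm1}.

This paper is about the corresponding question for planar inputs.

\begin{pro}
Let $X$ be a finite graph, possibly with colored and oriented edges. Let $\Count(X)$ be the problem of counting the homomorphisms from a given planar graph to $X$, and let $\Exist(X)$ be the problem of deciding whether there is one. For each of these two families of problems, is there an effective classification into polynomial cases and complete cases?
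\end{pro}

Planarity creates new easy cases, such as $4$-coloring and the Ising model. The known classifications are nevertheless dichotomies. For constraints on two points, existence is classified by Dvo\v r\'ak and Kupec \cite{dk} together with Kazda, Kolmogorov and Rol\'inek \cite{kkr}, and counting by Cai and Fu \cite{cf}. Hardness of $\Exist(X)$ for several families of undirected graphs is due to MacGillivray and Siggers \cite{ms}. Recently Liu and Meng \cite{lm2} obtained a counting dichotomy for one symmetric nonnegative matrix of any size.

We show that the answer to problem 1 is negative, for both families.

Our starting point is Banica's duality \cite{ba}, which identifies the planar algebra generated by the incidence matrices of $X$ with the invariants of its quantum automorphism group. The numbers in problem 1 are the values of the closed diagrams of this planar algebra. So we can take an easy graph, and replace a part of it by a twisted copy. If the twist is a quantum symmetry, no planar diagram detects it. If not, the duality produces a planar diagram which does, and this diagram makes the problem hard.

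\begin{thm}
If $\mathrm{FP}\neq\#\mathrm P$, the set of oriented graphs $X$ with two edge colors for which $\Count(X)$ is in $\mathrm{FP}$ is not recursively enumerable. No algorithm separates it from the set of those for which $\Count(X)$ is $\#\mathrm P$-complete.
\end{thm}

The closest earlier result is that of Cai, Maran and Young \cite{cmy}, who brought quantum automorphism groups into this subject. They prove undecidability for the existence of planar gadgets separating the vertices, which is an obstruction to one method of proving hardness. Theorem 1 concerns the complexity itself. It rests as well on the work of Man\v cinska and Roberson \cite{mr} and of Slofstra \cite{sl}.

For $\Exist(X)$ we again prescribe the behavior of planar diagrams first, and recover the graph afterwards. Vanishing is not a linear matter, so quantum groups are replaced here by a combinatorial reconstruction, due in essence to Ne\v set\v ril and Ossona de Mendez \cite{no}. The conclusion is stronger.

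\begin{thm}
For any language $L$ in $\mathrm{NP}$ there is a finite simple undirected graph $X$ such that $\Exist(X)$ and $L$ are equivalent under polynomial time Turing reductions. In particular, if $\mathrm P\neq\mathrm{NP}$, there is such a graph for which $\Exist(X)$ is neither in $\mathrm P$ nor $\mathrm{NP}$-complete.
\end{thm}

Feder and Vardi \cite{fv} showed that local coloring rules can express all of NP once they are allowed to test inequality of vertices. Homomorphism problems cannot do this. The new point is that in the plane no test is needed, because pieces of the triangular lattice can be continued in at most one way.

Theorem 1 is proved in sections 1--3, and theorem 2 in sections 4--7.

\section{Formalism}

A colored graph is a finite nonempty set $X$ with a finite family of $0$--$1$ matrices $d_c$ indexed by $X$, called incidence matrices. There is an arc of color $c$ from $x$ to $y$ when $d_c(x,y)=1$. We call $X$ oriented if it has no loops, and any two vertices are joined by at most one arc, all colors and both directions included. A simple graph corresponds to one symmetric matrix with zero diagonal.

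\begin{defi}
A diagram $F$ is a finite directed multigraph, with loops allowed, whose arcs carry colors of $X$. It is planar if its underlying graph is planar. Its value is
$$\hom(F,X)=\sum_{h:V(F)\to X}\ \prod_{e=(a,b)}d_{c(e)}(h(a),h(b))$$
where the product is over arcs. If $F$ has a root, $F_X(x)$ is the same sum restricted to the maps sending the root to $x$.
\end{defi}

For fixed $X$, the input of $\Count(X)$ is a planar diagram and the output is its value. The problem $\Exist(X)$ asks whether this value is nonzero. When $X$ is simple, the inputs can be taken to be simple planar graphs. Unless otherwise stated, reductions are polynomial time Turing reductions.

A matrix over a unital $C^*$-algebra is a magic biunitary if its entries are projections, summing to $1$ along each row and each column. Such a matrix is unitary. Let $H(X)$ be the universal $C^*$-algebra generated by a magic biunitary $v=(v_{yx})$ commuting with all $d_c$. A function $f$ on $X$ is called fixed if the following holds for any $y$.
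$$\sum_x v_{yx}f(x)=f(y)1$$

The duality is stated in \cite{ba}, theorem 6.1, for one self-adjoint matrix. An oriented colored graph can be encoded by such a matrix, see sections 2 and 3 of that paper. In Jones's spin planar algebra \cite{jo}, a tangle filled with incidence matrices is a planar diagram, with shaded regions as vertices and boxes as arcs. This gives the following formulation.

\begin{theo}[Banica]
Let $X$ be an oriented colored graph. The spaces of fixed vectors of the tensor powers of $v$ form the planar subalgebra of the spin planar algebra generated by the incidence matrices. In particular the fixed functions are the linear combinations of the functions $F_X$, with $F$ a connected rooted planar diagram.
\end{theo}

\section{Quantum isomorphisms}

Let $X^0,X^1$ be graphs with the same colors, and with matrices $d_c^0,d_c^1$.

\begin{defi}
A quantum isomorphism is a magic biunitary $u=(u_{yx})$, with $y\in X^1$ and $x\in X^0$, over a nonzero unital $C^*$-algebra, such that $d_c^1u=ud_c^0$ for any $c$.
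\end{defi}

Since $u$ is unitary, it also intertwines the transposed matrices. By summing the relation along a row or a column, and multiplying by $u_{yx}$, we see that $u_{yx}=0$ unless $x$ and $y$ have the same in-degree and out-degree in each color.

The next statement is due to Man\v cinska and Roberson \cite{mr} for simple graphs, and to Cai and Young \cite{cy} in general. We deduce it from theorem 1.1, using the disjoint union argument of \cite{lmr}.

\begin{theo}
Two oriented colored graphs $X^0,X^1$ are quantum isomorphic if and only if $\hom(F,X^0)=\hom(F,X^1)$ for any planar diagram $F$.
\end{theo}

\begin{proof}
Let $Y$ consist of $X^0$, $X^1$ and two new vertices $o_0,o_1$, with an arc of a new color from each vertex of $X^z$ to $o_z$. Let $v$ be the magic biunitary of $H(Y)$.

Assume that $u$ is a quantum isomorphism. The blocks $u$ and $u^t$, together with the transposition of $o_0,o_1$, form a magic biunitary commuting with the matrices of $Y$. Thus any fixed function has the same value at $o_0$ and $o_1$. Given a connected planar diagram $F$, add a root, and one arc of the new color from a vertex of $F$ to it. We get a fixed function whose value at $o_z$ is $\hom(F,X^z)$. Values are multiplicative over components, so the first implication follows.

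Conversely, assume that the planar values agree, and let $F$ be a connected rooted planar diagram for $Y$. A homomorphism sending the root to $o_z$ has image in $X^z\cup\{o_z\}$. The vertices sent to $o_z$ are exactly the root and the heads of the new arcs. If one of them is the tail of an arc, or the head of an old arc, then $F_Y(o_0)=F_Y(o_1)=0$. If not, $F_Y(o_z)=\hom(F',X^z)$, where $F'$ is obtained by deleting them. By theorem 1.1, no fixed function separates $o_0$ from $o_1$.

Degrees show that $v_{yo_0}=0$ for $y\neq o_0,o_1$. The Dirac mass at $o_0$ is not fixed, so the projection $p=v_{o_1o_0}$ is nonzero. Commutation with the new matrix and with its transpose gives the following formulae, for $y\in X^1$ and $x\in X^0$.
$$\sum_{x'\in X^0}v_{yx'}=p=\sum_{y'\in X^1}v_{y'x}$$

Thus the block $(v_{yx})$ is a quantum isomorphism over $pH(Y)p$.
\end{proof}

Consider now a finite system $E$ of linear equations over $\f_2$.
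$$\sum_{j\in V_c}x_j=b_c$$

An operator solution is a family of self-adjoint unitaries $U_j$ in a nonzero unital $C^*$-algebra such that, for any $c$, those with $j\in V_c$ commute and have product $(-1)^{b_c}$. Equations with at most one variable can be eliminated, and unused variables can be dropped. So we assume that $E$ is nonempty, that $|V_c|\geq2$ for any $c$, and that each variable occurs.

By \cite{cls}, an operator solution exists if and only if a certain element of a finitely presented group, computed from $E$, is nontrivial. Thus the systems without one are recursively enumerable. The undecidability theorem in \cite{sl} therefore takes the following form.

\begin{theo}[Slofstra]
The set of systems having an operator solution is not recursively enumerable.
\end{theo}

We use a colored version of the graphs in \cite{amr}. The colors will allow us to count homomorphisms by linear algebra.

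\begin{defi}
For $z\in\{0,1\}$, the graph $E^z$ has vertices $(j,a)$ with $a\in\f_2$, and vertices $(c,\alpha)$ with $\alpha\in\f_2^{V_c}$ and $\sum_j\alpha_j=zb_c$. For each pair $(c,j)$ with $j\in V_c$ there is a color, consisting of the arcs from $(c,\alpha)$ to $(j,\alpha_j)$.
\end{defi}

\begin{theo}
The system $E$ has an operator solution if and only if all planar diagrams have the same value in $E^0$ and in $E^1$.
\end{theo}

\begin{proof}
We apply theorem 2.1. Given an operator solution, let $e_j^a=(1+(-1)^aU_j)/2$. Define $u$ as follows, with the other entries equal to zero.
$$u_{(j,a'),(j,a)}=e_j^{a+a'}\qquad\qquad u_{(c,\alpha'),(c,\alpha)}=\prod_{j\in V_c}e_j^{\alpha_j+\alpha'_j}$$

The projections $\prod_j e_j^{\gamma_j}$ sum to $1$, and vanish unless $\sum_j\gamma_j=b_c$. Thus $u$ is a magic biunitary. Those with $\gamma_j=a$ sum to $e_j^a$, which is the intertwining relation for the color $(c,j)$.

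Conversely, let $u$ be a quantum isomorphism. Degrees show that it is block diagonal, with one block for each $j$ and one for each $c$. The transposed relation for the color $(c,j)$ gives the following formula.
$$u_{(j,0),(j,0)}-u_{(j,1),(j,0)}=\sum_{\alpha'}(-1)^{\alpha'_j}u_{(c,\alpha'),(c,0)}$$

Call this element $U_j$. For fixed $c$ the projections on the right form a partition of unity, so the $U_j$ with $j\in V_c$ are commuting self-adjoint unitaries with product $(-1)^{b_c}$.
\end{proof}

\section{The counting problem}

Let $F$ be a connected diagram for $E^z$, having at least one arc. The colors of the arcs prescribe at each vertex the first coordinate, $j$ or $c$, of its image. If two prescriptions conflict, both values $\hom(F,E^z)$ are zero. Otherwise the homomorphisms to $E^1$ are the solutions of a linear system over $\f_2$, and those to $E^0$ are the solutions of the associated homogeneous system.

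Since $|E^0|=|E^1|$, we get two facts, valid for any connected $F$. First, $\hom(F,E^0)$ can be computed in polynomial time. Second, if the two values differ then
$$\hom(F,E^1)=0<\hom(F,E^0).$$

\begin{defi}
For each $(z_1,z_2)\in\{0,1\}^2$ take a copy $Y_{z_1,z_2}$ of $E^{z_1z_2}$. The graph $Y(E)$ is the disjoint union of these four copies and of two vertices $0,1$. It has two more colors $\pi_1,\pi_2$, with an arc of color $\pi_i$ from each vertex of $Y_{z_1,z_2}$ to $z_i$.
\end{defi}

In other words there are three copies of $E^0$, and one twisted copy, lying over $(1,1)$.

\begin{theo}
If $E$ has an operator solution then $\Count(Y(E))$ is in $\mathrm{FP}$. If not, it is $\#\mathrm P$-complete.
\end{theo}

\begin{proof}
Let $F$ be a planar diagram, without isolated vertices. Call a vertex outer if it is the head of an arc of color $\pi_1$ or $\pi_2$. If an outer vertex is the tail of an arc, or the head of an arc of another color, the value is zero. Otherwise the outer vertices go to $\{0,1\}$, and each component $F_k$ of the remaining part goes to one of the four copies. We get the following formula.
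$$\hom(F,Y(E))=\sum\ \prod_k\hom\left(F_k,E^{z_{k1}z_{k2}}\right)$$

Here the sum is over bits $z_{k1},z_{k2}$, and over one bit $z_a$ for each outer vertex $a$, subject to $z_{ki}=z_a$ whenever an arc of color $\pi_i$ goes from $F_k$ to $a$.

Assume that $E$ has an operator solution. The diagrams $F_k$ are planar, so by theorem 2.3 each term equals $\prod_k\hom(F_k,E^0)$. The number of terms is the number of solutions of a system of equalities between bits. Both numbers can be computed in polynomial time.

Assume that $E$ has no operator solution. By theorem 2.3 there is a connected planar diagram $K$ having value $0$ in $E^1$ and value $q>0$ in $E^0$. Let $G$ be a simple planar graph with $e$ edges and no isolated vertices. Replace each edge $ab$ by a copy of $K$, with one of its vertices joined to $a$ by $\pi_1$ and to $b$ by $\pi_2$. The resulting diagram is planar. In the above formula the edge $ab$ contributes $0$ if $z_a=z_b=1$, and $q$ if not.

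The value is therefore $q^e$ times the number of independent sets of $G$. Counting independent sets in planar graphs is $\#$P-complete \cite{va}, and $\Count(Y(E))$ is clearly in $\#$P.
\end{proof}

\begin{exam}
The magic square.
\end{exam}

The Mermin--Peres system has $9$ variables and $6$ equations. It has an operator solution but no solution in $\f_2$, see \cite{cls}. Thus planar counting for the graph $Y(E)$, which has $170$ vertices, is in FP. Without planarity it is $\#$P-complete, because the incidence graph of $E$ can serve as $K$. Note that the planar algorithm uses only linear algebra over $\f_2$. For constraints on two points, by contrast, all the cases made easy by planarity come from perfect matchings \cite{cf}.

\bigskip

It remains to reduce the number of colors.

\begin{theo}
From a colored graph $Y$ without loops one can construct an oriented graph $X$ with two colors such that $\Count(X)$ and $\Count(Y)$ are equivalent.
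\end{theo}

\begin{proof}
Let $d_1,\ldots,d_{m-1}$ be the matrices of $Y$, repeated if necessary so that $m\geq5$, and let $d_0$ be the identity matrix. The vertex set of $X$ is $Y\times\z_m$. There is a red arc from $(y,i)$ to $(y,i+1)$, and a blue arc from $(y,i)$ to $(y',i+2)$ when $d_i(y,y')=1$. Since $m\geq5$, this graph is oriented.

For a connected planar diagram for $X$, the second coordinate of a homomorphism is determined by its value at one vertex. For each of the at most $m$ consistent choices, give a blue arc the color $i$ found at its tail. Then contract the red arcs and the arcs of color $0$. We get planar diagrams for $Y$, whose values add up to the required value.

Conversely, take a connected planar diagram for $Y$ and add one loop of color $0$. Replace each arc of color $i$ by a directed path consisting of $i$ red arcs, one blue arc, and $2m-i-2$ red arcs. Under a homomorphism to $X$ all original vertices have the same second coordinate $t$, and such a path imposes the relation $d_{i+t}$ on its ends. The images of its inner vertices are then determined. Only $d_0$ has nonzero diagonal entries, so the loop forces $t=0$. Thus the value is unchanged.
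\end{proof}

Theorems 3.1 and 3.2 associate to $E$, in a computable way, an oriented graph with two colors. Its planar counting problem is in FP when $E$ has an operator solution, and is $\#$P-complete otherwise. Together with theorem 2.2, this proves theorem 1.

\section{Local rules}

We turn to the existence problem. From now on all graphs are simple and undirected. In this section we construct a target graph out of a description of the planar graphs which should map to it.

\begin{defi}
Let $\Omega$ be a finite nonempty set. A rule consists of a connected graph $Q$, a list $T_1,\ldots,T_m$ of ordered triangles of $Q$, and a subset $C\subset\Omega^m$.

Given finitely many rules, a graph $G$ is admissible if there is a map $s$ from its ordered triangles to $\Omega$ such that
$$\left(s(hT_1),\ldots,s(hT_m)\right)\in C$$
for any rule and any homomorphism $h:Q\to G$.
\end{defi}

A rule with $C=\emptyset$ just forbids homomorphisms from $Q$. A graph which maps to an admissible graph is admissible. Since the graphs $Q$ are connected, disjoint unions of admissible graphs are admissible.

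A graph has tree-depth at most $r$ if its vertices can be arranged in a rooted forest with at most $r$ levels, such that each edge joins a vertex to one of its ancestors. We need the following result from \cite{no}.

\begin{theo}[Ne\v set\v ril, Ossona de Mendez]
For any $r$ there is $N$ such that the vertices of any planar graph can be partitioned into at most $N$ classes, with any $i\leq r$ classes inducing a subgraph of tree-depth at most $i$.
\end{theo}

The next statement is a version with values on triangles of the restricted dualities in \cite{no}, extended to colored patterns by Madelaine \cite{ma}. The proof follows their method.

\begin{theo}
For any finite set of rules there is a finite graph $X$ such that a planar graph maps to $X$ if and only if it is admissible.
\end{theo}

\begin{proof}
We show that any admissible planar graph $G$ maps to an admissible graph whose size is bounded in terms of the rules. We can then take for $X$ the disjoint union of all admissible graphs within this bound, one for each isomorphism class.

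Let $r\geq2$ bound the number of vertices of the graphs $Q$. Let $s$ be as in definition 4.1, and let $\lambda(x)$ be the class of $x$ in theorem 4.1. Each class is independent, and any two classes induce a disjoint union of stars. Choose a center in each star and orient its edges towards the center. A vertex has at most one out-neighbor in each class. An edge $xy$ is oriented from $x$ to $y$ exactly when $x$ has an out-neighbor in the class $\lambda(y)$.

Let $\mu(x)$ consist of the following data.

(1) The class of $x$, and the set of classes of its out-neighbors.

(2) For each directed path $x\to y\to z$ spanning a triangle, the pair $(\lambda(y),\lambda(z))$, together with the values of $s$ on the six orderings of $x,y,z$.

The pair in (2) determines the path, and $\mu$ takes boundedly many values. The values of $\mu$ on a triangle determine the orientation of its edges. Any oriented triangle contains a directed path through its three vertices, so they determine $s$ as well. Thus there is a function $\theta$, which we extend arbitrarily to all triples of values, such that the following holds on ordered triangles.
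$$s(x,y,z)=\theta(\mu(x),\mu(y),\mu(z))$$

For a set $I$ of at most $r$ classes let $G_I$ be the induced subgraph. We claim that there is a homomorphism $f_I:G_I\to G_I$ which preserves $\mu$ and has image of bounded size. Take a rooted forest for $G_I$ with at most $r$ levels. Decorate each vertex by $\mu$, and by the set of levels of the ancestors adjacent to it. Working from the leaves upwards, fold isomorphic decorated sibling subtrees onto one of them, and finally do the same with whole trees. Each folding is a homomorphism preserving $\mu$. By induction on height, the remaining subtrees have boundedly many isomorphism types, hence bounded size. This proves the claim.

Identify $x$ and $y$ when $\mu(x)=\mu(y)$ and $f_I(x)=f_I(y)$ for any $I$ containing their class. The quotient graph $G'$ has bounded size, and has no loops because classes are independent. Define $s'$ on its ordered triangles by using $\theta$ and $\mu$.

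Consider a rule and a homomorphism $h:Q\to G'$, and let $I$ be the set of classes met by its image. The map $f_I$ factors through the corresponding part of $G'$, so we get a homomorphism $f_Ih:Q\to G$. Since $f_I$ preserves $\mu$ we have $s'(hT_k)=s(f_IhT_k)$ for any $k$. Thus the rule holds for $h$, and $G'$ is admissible.
\end{proof}

\section{Wheels}

The triangular lattice has vertex set $\z^2$. Its six directions, indexed by $\z_6$, are as follows.
$$e_0,\ldots,e_5=(1,0),\ (1,1),\ (0,1),\ (-1,0),\ (-1,-1),\ (0,-1)$$

The map $\rho(i,j)=i+2j$ to $\z_7$ sends them to $1,3,2,-1,-3,-2$, which are distinct and nonzero.

Fix a finite set $M$ of marks. In this section and the next one $G$ is a planar graph in which each vertex has at most one label from $\z_7\times M$. The two components of a label are called residue and mark.

\begin{defi}
A cell is a tuple $(x;y_0,\ldots,y_5)$ of labeled vertices such that each $y_k$ is adjacent to $x$ and to $y_{k+1}$, and the residue of $y_k$ is that of $x$ plus $\rho(e_k)$. The vertex $x$ is the hub, and its mark is the mark of the cell.
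\end{defi}

A vertex can be the hub of arbitrarily many cells. However, planarity limits their overlaps.

\begin{theo}
(a) Two cells with the same hub which agree in three of the six other positions are equal.

(b) At most two cells have a given hub and given vertices in two consecutive positions $k,k+1$.
\end{theo}

\begin{proof}
Among the neighbors of a vertex $x$ we cannot have three internally disjoint paths with the same two ends, each having an inner vertex. Indeed, by joining $x$ to one inner vertex of each path we would get a subdivision of $K_{3,3}$. Note also that for cells with hub $x$, vertices in different positions are different, because of their residues.

In (a), assume that the cells differ, and take a maximal cyclic interval of positions where they do. They agree at the two positions $k,l$ bordering this interval, and these are distinct. Through the interval the two cells give two paths from $y_k$ to $y_l$. The rest of the first hexagon is a third path, having a third position of agreement in its interior. This is the excluded configuration.

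In (b), three such cells would differ pairwise in all the other positions, by (a). Their long paths from $y_k$ to $y_{k+1}$ give the excluded configuration again.
\end{proof}

Two wheels centered at adjacent points of the lattice have four common vertices. We take this as a definition.

\begin{defi}
The cell $(x';y'_0,\ldots,y'_5)$ is a $k$-neighbor of the cell $(x;y_0,\ldots,y_5)$ if
$$x'=y_k,\qquad y'_{k+2}=y_{k+1},\qquad y'_{k+3}=x,\qquad y'_{k+4}=y_{k-1}.$$
\end{defi}

The same equalities say that the second cell is a $(k+3)$-neighbor of the first one. They prescribe a hub and three positions, so theorem 5.1 gives the following result.

\begin{coro}
A cell has at most one $k$-neighbor. The operations $\W$ and $\So$ of taking the $3$-neighbor and the $5$-neighbor are injective partial maps on the set of cells.
\end{coro}

The letters stand for west and south. We want to store information on cells, whereas definition 4.1 stores it on triangles. For a cell $p$ let $T(p)=(x,y_0,y_1)$ and $T'(p)=(x,y_1,y_2)$.

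\begin{theo}
For any finite nonempty set $\Sigma$ there are a finite set $\Omega$ and a map $\delta:\Omega^2\to\Sigma$, independent of $G$, such that any function from the cells to $\Sigma$ is of the form
$$p\mapsto\delta\left(s(T(p)),s(T'(p))\right)$$
for some map $s$ from the ordered triangles to $\Omega$.
\end{theo}

\begin{proof}
Let $\Omega=\{1,2,3\}\times\Sigma^3$. We view its elements as consisting of an address and a table with three entries. The map $\delta$ reads the table of its first argument at the address of the second one.

Join $T'(p)$ to $T'(q)$ when $p\neq q$ and $T(p)=T(q)$. By theorem 5.1 (a) this auxiliary graph has no loops, and by (b) its degrees are at most $2$. So we can choose addresses which are different on joined triangles. Distinct cells then read distinct entries of the tables, and these entries can be filled independently.
\end{proof}

\section{Boards and computations}

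We encode computations on the cells. Marking a grid inductively, and running on it a machine with fixed head movements, is the method of Feder and Vardi \cite{fv}. Corollary 5.1 takes the place of their inequalities.

We use seven marks. Three of them, $\mathsf o,\mathsf l,\mathsf i$, stand for origin, left side and interior. The other four, $0,1,?,\Box$, are called letters.

\begin{defi}
A cell $p$ is supported in the following four cases.

(a) It has mark $\mathsf o$. It has no parents.

(b) Its mark is a letter, and $\W p$ exists and is marked by $\mathsf o$ or a letter. Its parent is $\W p$.

(c) It has mark $\mathsf l$, and $\So p$ exists and is marked by $\mathsf o$ or $\mathsf l$. Its parent is $\So p$.

(d) It has mark $\mathsf i$, the cells $\So\W p$ and $\W\So p$ exist and are equal, $\W p$ is marked by $\mathsf l$ or $\mathsf i$, and $\So p$ is marked by a letter or $\mathsf i$. Its parents are $\W p$, $\So p$ and $\So\W p$.

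The active cells form the smallest set which contains a supported cell whenever it contains all its parents.
\end{defi}

A set $D\subset\n^2$ is a lower set if it is stable under decreasing coordinates. Here $0\in\n$.

\begin{theo}
The active cells are partitioned into boards, one for each cell with mark $\mathsf o$. Each board is identified with a finite lower set $D\subset\n^2$. The cell $(i,j)$ falls under (a), (b), (c), (d) according as $i=j=0$, $i>0=j$, $i=0<j$, or $i,j>0$. We have $\W(i,j)=(i-1,j)$ if $i>0$, and $\So(i,j)=(i,j-1)$ if $j>0$.
\end{theo}

\begin{proof}
List the active cells so that each comes after its parents. We give them successively an origin and coordinates, keeping the last two assertions true. In cases (a), (b), (c) the choice is clear.

In case (d), let $q=\So\W p=\W\So p$ have origin $o$ and coordinates $(i,j)$. The mark of $\W p$ shows that its second coordinate is positive, so it has origin $o$ and coordinates $(i,j+1)$. In the same way $\So p$ has origin $o$ and coordinates $(i+1,j)$. We give $p$ the origin $o$ and the coordinates $(i+1,j+1)$.

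The coordinates occurring with a given origin form a lower set. A cell $p$ with origin $o$ and coordinates $(i,j)$ satisfies $\W^i\So^jp=o$, so by corollary 5.1 it is unique.
\end{proof}

The word of a board is obtained by reading the marks at $(1,0),(2,0),\ldots$, stopping before the first $\Box$ or at the end of the row. It belongs to $\{0,1,?\}^*$.

Fix a language $L\subset\{0,1\}^*$ in NP. Choose a polynomial $g$ with positive integer coefficients bounding the length of witnesses and the time needed to verify them. Consider the padded language
$$L'=\{w\,?^{g(|w|)}\mid w\in L\}.$$

A filling of a word is obtained by replacing each $?$ by one of two new symbols $0',1'$. There is a deterministic one-tape machine with the following properties. It is started on square $0$, containing an end marker. This is followed by a filling of a word $v\in\{0,1,?\}^*$, and then by the blank $\Box$.

(1) It stays within the squares $0,\ldots,|v|+1$.

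(2) It halts on square $0$, accepting or rejecting, after exactly $t(|v|)$ steps, where $t$ is polynomially bounded.

(3) It accepts some filling of $v$ if and only if $v\in L'$.

Indeed, the padding leaves room for checking the form of $v$ and for verifying the witness, on extra tracks. For (2) we simulate one step during each complete sweep of the tape, and stop after a number of sweeps depending only on $|v|$, counted on one more track. The number $t(n)$ is computed by running the machine on $0^n$.

Let $\Delta$ be the set of possible contents of a square, including the state when the head is there. Let $c_j(k)$ be the content of square $k$ at time $j$. Negative squares are blank, and nothing changes after halting. There is a map $\phi:\Delta^3\to\Delta$ giving $c_{j+1}(k)$ in terms of $c_j(k-1),c_j(k),c_j(k+1)$. With $a(i,j)=c_j(i-j)$ this becomes
$$a(i,j+1)=\phi\left(a(i-2,j),a(i-1,j),a(i,j)\right)$$
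and we have $a(i,j)=\Box$ for $i<0$.

The cell $(i,j)$ should carry the pair $(a(i-1,j),a(i,j))$. Let $\Sigma$ consist of a symbol $*$ and of the pairs in $\Delta^2$ not involving the rejecting state.

\begin{defi}
A function from the cells to $\Sigma$ is correct if the following holds for each supported cell $p$ none of whose parents has value $*$, according to its case in definition 6.1.

(a) The value of $p$ is $(\Box,\alpha_0)$, where $\alpha_0$ is the end marker scanned in the initial state.

(b) If $\W p$ has value $(\alpha,\beta)$ then $p$ has value $(\beta,\gamma)$. Here $\gamma$ is $0'$ or $1'$ if the mark of $p$ is $?$, and is the mark of $p$ otherwise.

(c) If $\So p$ has value $(\alpha,\beta)$ then $p$ has value $(\Box,\phi(\Box,\Box,\beta))$.

(d) If $\So\W p$ has value $(\alpha,\beta)$, and the values of $\So p$ and $\W p$ have second entries $\gamma$ and $\eta$, then $p$ has value $(\eta,\phi(\alpha,\beta,\gamma))$.
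\end{defi}

A board with word $v$ is called large if it contains the point $(t(|v|),t(|v|))$.

\begin{theo}
A correct function exists if and only if the words of all large boards belong to $L'$.
\end{theo}

\begin{proof}
Consider a board $D$ with word $v$. Take a filling of its bottom row, extend it by blanks, and run the machine. By (1), the symbols after the first blank are never read. By (2), the rejecting state occurs in $a(i,j)$ exactly when the filling of $v$ is rejected and $i=j\geq t(|v|)$. Since $D$ is a lower set, the pairs $(a(i-1,j),a(i,j))$ with $(i,j)\in D$ all belong to $\Sigma$ unless $D$ is large and the filling is rejected.

Assume that a correct function is given. By induction no active cell has value $*$. On each board condition (b) selects a filling, and by induction on $i+j$ the values are the above pairs. Thus on a large board the filling is accepted, and $v\in L'$.

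Conversely, choose an accepted filling for each large board, and any filling for the other boards. Give the active cells the corresponding pairs, and give the other cells the value $*$. The conditions hold at active cells by construction. A supported cell which is not active has a parent which is not active, so no condition applies to it.
\end{proof}

\section{Undirected graphs}

The inputs of $\Exist(X)$ carry no labels, so these must be read from the graph itself. There are $49$ labels, which we number $1,\ldots,49$.

Let $R$ be the graph with vertices $0,1,\ldots,147$, where $i$ and $j$ are adjacent when $|i-j|\in\{1,2,147\}$. This is a strip of triangles with an extra edge joining its ends, so it is planar.

\begin{theo}
The graph $R$ is not $3$-colorable, and its only endomorphisms are the identity and the reflection $i\mapsto147-i$.
\end{theo}

\begin{proof}
A $3$-coloring of the strip has period $3$, so it gives $0$ and $147$ the same color. After deleting a vertex $j$ we get a proper $3$-coloring, by using $i$ modulo $3$ for $i<j$ and $i-1$ modulo $3$ for $i>j$. Thus an endomorphism is onto, hence is an automorphism.

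The triangles are the sets $\{i,i+1,i+2\}$. They form a path under the relation of sharing an edge, and an automorphism fixes or reverses this path. A vertex is determined by the set of triangles containing it, and the result follows.
\end{proof}

\begin{defi}
A vertex $x$ of a graph $G$ has label $\ell\in\{1,\ldots,49\}$ if some homomorphism $R\to G$ sends $\ell$ to $x$.
\end{defi}

We can now prove theorem 2, in a more precise form.

\begin{theo}
For any $L$ in $\mathrm{NP}$ there is a finite simple graph $X$ with the following properties.

(a) Given a planar graph $G$, one can in polynomial time either conclude that $G$ does not map to $X$, or produce a list of words such that $G$ maps to $X$ if and only if all of them are in $L$.

(b) Given a word $w$, one can construct in polynomial time a planar graph $G_w$ which maps to $X$ if and only if $w\in L$.
\end{theo}

\begin{proof}
Take $\Sigma$ from section 6, and $\Omega,\delta$ from theorem 5.2. We use two kinds of rules.

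First, for any labels $\ell\neq\ell'$ we forbid the graph made of two copies of $R$, with the vertex $\ell$ of one identified with the vertex $\ell'$ of the other. These rules say that no vertex has two labels.

Second, consider one of the four cases in definition 6.1. Take one wheel for $p$ and one for each parent, and glue them as required by the neighbor relations of that case. The resulting graph is connected, and has no loops because it maps to the lattice. Label its vertices in any way which makes the wheels into cells with the required marks. At each vertex attach a copy of $R$, by the vertex numbered by the label. This gives a graph $Q$. Its listed triangles are the triangles $T,T'$ of the wheels, and $C$ says that the values decoded by $\delta$ satisfy the condition in definition 6.2. We include all these rules, which are finite in number.

Let $G$ be planar, with no vertex having two labels. A homomorphism from such a graph $Q$ to $G$ gives a supported cell together with its parents, and each supported cell arises in this way. By theorem 5.2, $G$ is admissible if and only if a correct function exists.

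Let $X$ be the graph given by theorem 4.2. By theorem 6.2, a planar graph maps to $X$ if and only if no vertex has two labels and the words of all large boards are in $L'$.

(a) Since $R$ and the wheel have fixed size, labels, cells and boards can be computed in polynomial time. If a vertex has two labels, or if the word of a large board is not of the form $w\,?^{g(|w|)}$, there is no homomorphism. Otherwise we list the words $w$ coming from large boards.

(b) Let $v=w\,?^{g(|w|)}$ and $n=\max(|v|+1,t(|v|))$. Take the subgraph of the triangular lattice induced on $\{-1,\ldots,n+1\}^2$, with residues given by $\rho$. Mark $(0,0)$ by $\mathsf o$, the points $(0,1),\ldots,(0,n)$ by $\mathsf l$, and the points $(1,0),\ldots,(n,0)$ by the letters of $v$ followed by blanks. Mark the other points by $\mathsf i$. At each point attach a copy of $R$, by the vertex numbered by its intended label. This gives a planar graph $G_w$.

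Call pieces the lattice part and the copies of $R$. They are induced subgraphs without common edges, and each triangle lies in one of them. The vertices of $R$ are covered by a chain of triangles in which consecutive ones share an edge, so any homomorphism $R\to G_w$ has image in one piece. The lattice is $3$-colored by $i+j$ modulo $3$, so this piece is a copy of $R$. By theorem 7.1 the labels of the vertex $k$ of a copy are the elements of
$$\{k,147-k\}\cap\{1,\ldots,49\}.$$

Thus no vertex has two labels, and the lattice points have their intended labels.

A cell lies in one piece as well. Its hub has six distinct neighbors there, while degrees in $R$ are at most $4$. So the cells are exactly the lattice wheels centered at the points of $\{0,\ldots,n\}^2$. They form a single board, which is large and has word $v$. Thus $G_w$ maps to $X$ if and only if $w\in L$.
\end{proof}

Ladner's theorem \cite{la} says that if $\mathrm P\neq\mathrm{NP}$ then some language in NP is neither in P nor NP-hard under Turing reductions. This gives the last assertion of theorem 2.

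\begin{coro}
If $\mathrm P\neq\mathrm{NP}$, there is a finite simple graph $X$ such that $X$-coloring of planar graphs is neither in $\mathrm P$ nor $\mathrm{NP}$-complete.
\end{coro}

We close with some comments on the scope of the results.

\begin{rema}
Concrete problems.
\end{rema}

Theorem 7.2 is unconditional. For instance there is a graph whose planar coloring problem is equivalent to graph isomorphism, and another one for which it is equivalent to factoring integers. The graphs coming from theorem 4.2 are enormous, and we have no information on the smallest examples.

\begin{rema}
What remains open for counting.
\end{rema}

Theorem 1 excludes an effective counting dichotomy. It also shows that no list of sufficient conditions with finite checkable certificates can cover the easy cases, unless $\mathrm{FP}=\#\mathrm P$. It does not exclude a dichotomy with an undecidable criterion, and for the graphs $Y(E)$ theorem 3.1 is exactly such a dichotomy. We do not know whether there are planar counting problems of intermediate complexity.

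\begin{rema}
One matrix.
\end{rema}

Theorem 1 uses two matrices with entries $0$ and $1$, while one symmetric nonnegative matrix is covered by the dichotomy in \cite{lm2}. Our construction says nothing about counting for one non-symmetric matrix, or for one symmetric matrix with entries of both signs.

\end{document}
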